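\documentclass[11pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,mathtools,esint,enumitem}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\sfd}{{\sf d}}
\newcommand{\Ric}{{\sf Ric}}
\newcommand{\Sect}{{\sf Sect}}
\newcommand{\avr}{{\sf AVR}}
\newcommand{\Vol}{{\rm Vol}}
\newcommand{\Cut}{{\rm Cut}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\mm}{\mathfrak m}
\newcommand{\HH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\newcommand{\jy}{\langle y\rangle}
\renewcommand{\d}{{\rm d}}
\renewcommand{\phi}{\varphi}
\newcommand{\fr}{\hfill$\blacksquare$}

\title[Nonexistence of isoperimetric sets and the sharp curvature threshold]{Nonexistence of isoperimetric sets under nonnegative Ricci curvature and Euclidean volume growth, and the sharp curvature threshold}
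\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
In every dimension $n\ge3$ we construct complete manifolds with positive Ricci curvature and Euclidean volume growth that contain no isoperimetric set of any volume, and on which extremizing sequences for the sharp $p$-Sobolev inequality concentrate at any prescribed rate. This settles questions of Antonelli--Bru\`e--Fogagnolo--Pozzetta, of Antonelli and of Nobili--Violo. A variant with bounded geometry has no isoperimetric sets of large volume. The examples have sectional curvature at least $-\eta(1+r)^{-n}$ with $\eta$ arbitrarily small, and we show that this is the exact threshold. If the negative part of the sectional curvature is $o(r^{-n})$, or integrable, then large isoperimetric sets exist and, outside the Euclidean case, extremizing sequences vanish. This follows from a splitting theorem for manifolds whose asymptotic cone contains a line.
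\end{abstract}
\maketitle
\allowdisplaybreaks
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}
This paper is about minimizing sequences for the isoperimetric and Sobolev inequalities on complete Riemannian manifolds $(M,g)$ of dimension $n\ge3$ such that
\begin{equation}\label{eq:AVR}
\Ric_g\ge0,\qquad \theta\coloneqq\avr(M)=\lim_{R\to\infty}\frac{\Vol(B_R(x))}{\omega_nR^n}>0.
\end{equation}
In this class both inequalities are known in sharp form. By \cite{Br,BK} (and \cite{AFM} for $n=3$), sets of finite volume satisfy
\begin{equation}\label{eq:iso}
P(E)\ge c_\theta\Vol(E)^{\frac{n-1}{n}},\qquad c_\theta\coloneqq n(\omega_n\theta)^{\frac1n},
\end{equation}
and for $p\in(1,n)$, $p^*=np/(n-p)$, we have
\begin{equation}\label{eq:sob}
\|u\|_{L^{p^*}(M)}\le\theta^{-\frac1n}S_{n,p}\|\nabla u\|_{L^p(M)},\qquad\forall u\in\dot W^{1,p}(M),
\end{equation}
where $S_{n,p}$ is the Euclidean constant. Neither has a nontrivial equality case unless $M=\R^n$ (\cite{APPS,NVPS}). Two problems then arise. The first is whether the infimum
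\[
I(v)\coloneqq\inf\{P(E)\colon\Vol(E)=v\}
\]
is attained; a minimizer is called an \emph{isoperimetric set}. The second is to describe \emph{extremizing sequences} for \eqref{eq:sob}, that is, sequences along which the ratio of the two sides tends to one. Nobili and Violo \cite[Theorem 1.1]{NV} proved that these are asymptotic in gradient norm to multiples of the bubbles
\[
U_{\lambda,z}\coloneqq U\big(\sfd(\cdot,z)/\lambda\big),\qquad U(s)\coloneqq\big(1+s^{\frac p{p-1}}\big)^{-\frac{n-p}{p}}.
\]
What remains is to locate the width $\lambda$ and the centre $z$.

\medskip

Both problems are understood when $\Sect_g\ge0$. Antonelli, Bru\`e, Fogagnolo and Pozzetta \cite{ABFP} showed that isoperimetric sets then exist for all large volumes. By \cite[Theorem 1.2]{NV}, if $\theta<1$ then extremizing sequences \emph{vanish}, meaning that $\lambda\to\infty$, and $z$ can be kept fixed up to isometries. The two proofs use that, under $\Sect_g\ge0$, a line in the asymptotic cone comes from a line in $M$. This is false under \eqref{eq:AVR} alone (\cite{KW,CN}), but it was not known whether the conclusions fail as well. For instance, the example of Kasue and Washio \cite{KW} has isoperimetric sets of every volume \cite[Section 1.4]{ABFP}, and the nonexistence theorem of Antonelli and Glaudo \cite{AG} concerns small volumes only.

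Existence for large volumes under \eqref{eq:AVR} is posed as an open problem in \cite[Section 1.4]{ABFP}, and \cite[Question 7]{An} asks whether such a manifold can have no isoperimetric sets at all. On the Sobolev side, \cite[Theorem 5.4]{NV} gives vanishing provided that
\begin{equation}\label{eq:gap}
\inf_{x\in M}\Vol(B_r(x))>\theta\omega_nr^n\qquad\text{for some }r>0,
\end{equation}
and it is left open there whether \eqref{eq:gap} holds whenever $\theta<1$.

\medskip

\noindent\textbf{Main results}. We answer these questions, and we determine how much negative sectional curvature the two theorems above can tolerate. Fix a base point $o$ and set $\sfd_o\coloneqq\sfd(o,\cdot)$.

\begin{theorem}\label{thm:main}
For all $n\ge3$, $\theta\in(0,1)$ and $\eta_0>0$ there is a complete smooth metric $g$ on $M=\R^n$ with
\begin{equation}\label{eq:curv}
\Ric_g>0,\qquad\avr(M)=\theta,\qquad\Sect_g\ge-\eta_0(1+\sfd_o)^{-n},
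\end{equation}
for which the following hold:
\begin{enumerate}[label={\rm\roman*)}]
\item $\inf_{x\in M}\Vol(B_r(x))=\theta\omega_nr^n$ for every $r>0$;
\item $I(v)=c_\theta v^{\frac{n-1}n}$ for every $v>0$, and there is no isoperimetric set of any volume;
\item for every $p\in(1,n)$ and every sequence $\lambda_j>0$ there are $z_j\in M$, with $\sfd_o(z_j)/(1+\lambda_j)\to\infty$, such that $U_{\lambda_j,z_j}$ is extremizing for \eqref{eq:sob}.
\end{enumerate}
\end{theorem}

By i), the curvature of this metric is unbounded. That is not the reason why large isoperimetric sets fail to exist.

\begin{theorem}\label{thm:bounded}
For all $n\ge3$, $\theta\in(0,1)$ and $\eta_0>0$ there is a complete metric on $\R^n$ that satisfies \eqref{eq:curv}, has positive injectivity radius and bounded curvature together with all covariant derivatives, and has no isoperimetric set of volume $v$ for any sufficiently large $v$.
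\end{theorem}

The decay rate in \eqref{eq:curv} cannot be improved. Denote by $K(x)\coloneqq\max\{0,-\min\Sect_x\}$ the negative part of the sectional curvature at $x$, and consider the condition
\begin{equation}\label{eq:H}
K\le f+h,\qquad\text{where }f,h\ge0,\quad f\in L^1(M),\quad h=o(\sfd_o^{-n})\text{ at infinity}.
\end{equation}

\begin{theorem}\label{thm:positive}
Let $(M,g)$ satisfy \eqref{eq:AVR} and \eqref{eq:H}. Then isoperimetric sets exist for all sufficiently large volumes. Suppose further that $\theta<1$, write $M=\R^k\times N$ where $N$ contains no line, and fix $y_0\in N$. Then, for every $p\in(1,n)$ and every extremizing sequence $(u_j)$ for \eqref{eq:sob}, there are $a_j\in\R$, $\lambda_j\to\infty$ and $z_j\in\R^k\times\{y_0\}$ such that
\begin{equation}\label{eq:close}
\frac{\|\nabla(u_j-a_jU_{\lambda_j,z_j})\|_{L^p(M)}}{\|\nabla u_j\|_{L^p(M)}}\to0.
\end{equation}
\end{theorem}

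This is a consequence of the following splitting theorem.

\begin{theorem}\label{thm:split}
Let $(M,g)$ satisfy \eqref{eq:AVR} and \eqref{eq:H}. If some asymptotic cone of $M$ contains a line, then $M$ splits isometrically a line and $\Sect_g\ge0$.
\end{theorem}

We add a few comments on these statements.
\begin{enumerate}[label=\roman*)]
\item The asymptotic cone of our examples contains a line. Hence Theorems \ref{thm:positive} and \ref{thm:split} are sharp in each dimension $n\ge3$. In \eqref{eq:H} one can neither replace $o(\sfd_o^{-n})$ by $\eta_0\sfd_o^{-n}$, however small $\eta_0$ is, nor replace $L^1$ by any $L^q$ with $q>1$.
\item The restriction $n\ge3$ is necessary, since nonnegatively curved complete surfaces have isoperimetric sets of every area \cite{Ri}.
\item Theorem \ref{thm:bounded} is complementary to the result of Mondino and Nardulli \cite{MN}, which gives existence for all volumes when every limit at infinity is Euclidean. We do not determine what happens for small volumes in that example.
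\item Theorem \ref{thm:main} iii) shows that both conclusions of \cite[Theorem 1.2]{NV}, on the width and on the centre, fail under Ricci bounds; see Remark \ref{rmk:fail}.
\end{enumerate}

The examples are explicit. We take a hypersurface of $\R^{n+1}$ whose parallel sections sharpen towards a cone at both ends of an axis. Such a hypersurface cannot be convex, but we make the defect of convexity decay very fast. A conformal change of the ambient metric then restores convexity and creates positive Ricci curvature along the axis direction. The use of convex sets that sharpen at infinity is inspired by \cite{AG}, and the use of a superharmonic factor to gain Ricci curvature along a line by \cite{KW}.

For Theorem \ref{thm:split} we show that, unless $M$ splits, the Laplacian of a horofunction cannot have mass $o(R)$ on $B_R(o)$. This uses the superharmonicity of $1-|\nabla u|^2$ for harmonic $u$, as in Li and Tam \cite{LT}. We then prove that \eqref{eq:H} forces the mass to be $o(R)$.

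\section{Preliminaries}
Throughout this section $(M,g)$ satisfies \eqref{eq:AVR}.

\subsection{Volume and asymptotic cones}
By the Bishop--Gromov inequality, $V(x,r)\coloneqq\Vol(B_r(x))/(\omega_nr^n)$ is nonincreasing in $r$, with limits $1$ at zero and $\theta$ at infinity, and
\begin{equation}\label{eq:BG}
P(B_r(x))\le\frac nr\Vol(B_r(x)).
\end{equation}
An \emph{asymptotic cone} is a pointed Gromov--Hausdorff limit of $(M,R_j^{-1}\sfd,o)$ with $R_j\to\infty$. By \cite{CC1,CC2}, the rescaled volumes converge to $\HH^n$, the limit is a metric cone with tip at its base point, and it splits along any line that it contains. A point of the cone at which $V\equiv\theta$ is also a tip \cite{DG}, and a cone with two distinct tips contains a line (see the proof of \cite[Lemma 4.2]{ABFP}).

\subsection{The isoperimetric profile}
\begin{theorem}[{\cite[Theorem 1.1]{APPS}}]\label{thm:APPS}
Inequality \eqref{eq:iso} holds on every ${\sf RCD}(0,n)$ space $(X,\sfd,\HH^n)$ with $\avr(X)=\theta>0$. Equality holds for a set of positive finite measure if and only if $X$ is a cone and the set is a ball centred at a tip.
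\end{theorem}

\begin{theorem}[{\cite[Theorems 1.2, 1.4 and Corollary 1.3]{ABFP}}]\label{thm:ABFP}
The profile $I$ of $M$ is concave. If $\Sect_g\ge0$, or if no asymptotic cone of $M$ contains a line, then isoperimetric sets exist for all large volumes.
\end{theorem}

Testing with balls and using \eqref{eq:iso} and \eqref{eq:BG}, we also get
\begin{equation}\label{eq:profile}
I(v)\le c_1v^{\frac{n-1}n},\qquad\lim_{v\to\infty}I(v)\,v^{-\frac{n-1}n}=c_\theta.
\end{equation}

\subsection{Potential theory}
Nonnegative subharmonic functions satisfy the mean value inequality \cite{LS}
\begin{equation}\label{eq:mean}
\sup_{B_r(x)}\psi\le C_n\fint_{B_{2r}(x)}\psi.
\end{equation}
By \cite{LY,CY}, the heat kernel and the minimal Green function satisfy, with $\sfd=\sfd(x,y)$,
\begin{equation}\label{eq:kernel}
ct^{-\frac n2}e^{-C\sfd^2/t}\le p_t(x,y)\le Ct^{-\frac n2}e^{-c\,\sfd^2/t},\qquad G(x,y)\le C\sfd^{2-n},\qquad|\nabla_xG(x,y)|\le C\sfd^{1-n}.
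\end{equation}

\section{Convex hypersurfaces in a conformally flat space}\label{sec:construction}
Fix $n\ge3$ and $\theta\in(0,1)$, and let $m>0$ solve $(1+m^2)^{-\frac{n-2}2}=\theta$. We write $y=(t,x)\in\R\times\R^{n-1}=\R^n$, $\jy=\sqrt{1+|y|^2}$, and $(t,x,z)$ for points of $\R^{n+1}$. Euclidean derivatives are denoted by $D$. The model space is the cone $\{z=m|x|\}$, that is, $\R^n$ with the metric
\[
g_{\sf C}\coloneqq|\d y|^2+m^2(\d|x|)^2.
\]
It is the product of a line with the cone over an $(n-2)$-sphere of radius $(1+m^2)^{-1/2}$. Thus it is an ${\sf RCD}(0,n)$ space with asymptotic volume ratio $\theta$, and its tips are the points of the \emph{axis} $\{x=0\}$.

Set $\gamma\coloneqq1/4$ and $A\coloneqq2n+4$. Four parameters $\beta,\delta,\eta,\mu\in(0,1/2)$ will be chosen small, in this order, always with $8\delta\le m$ and $\mu\le\delta^2$. In this section the constants $c,C>0$ depend only on $n$ and $\theta$.

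\subsection{The hypersurface}
We treat two cases at the same time:
\[
{\rm(a)}\quad\eps(y)\coloneqq\mu\jy^{-n},\qquad\qquad{\rm(b)}\quad\eps(y)\coloneqq\mu.
\]
In both, $|D\eps|+|D^2\eps|\le C\mu\jy^{-n-1}$. Define $\ell\coloneqq\sqrt{|x|^2+\eps^2}$, $\tau\coloneqq\mu\log\cosh t$ and
\[
\Phi(y)\coloneqq m\ell+\delta\,\Xi(\tau,\ell),\qquad\Xi(\tau,\ell)\coloneqq\int_1^\infty\big(e^{-\ell/s-\tau/s^A}-1\big)s^{-\gamma}\,\d s.
\]
The function $\Phi$ is smooth on $\R^n$, we have $0\le\ell,\tau\le\jy$, and
\begin{equation}\label{eq:DPhi}
\d\Phi=(m-w)\,\d\ell+\delta\,\Xi_\tau\tau'\,\d t,\qquad w\coloneqq\delta\int_1^\infty e^{-\ell/s-\tau/s^A}s^{-1-\gamma}\,\d s\in(0,m/2].
\end{equation}

\begin{lemma}\label{lem:Phi}
We have $|D\Phi|\le C$, $|\Phi|\le C\jy$ and, for all $v=(v_t,v_x)\in\R^n$,
\begin{gather}
|\Phi_t|\le C\mu^{\frac12}\jy^{-\frac12},\qquad|\Phi-x\cdot D_x\Phi|\le C\delta\jy^{1-\gamma},\label{eq:first}\\
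D^2\Phi(v,v)\ge c\delta\jy^{-1-\gamma}|v_x|^2-C\mu\jy^{-n}|v|^2.\label{eq:second}
\end{gather}
\end{lemma}
\begin{proof}
For $s\ge1$ we have $e^{-\ell/s}\le Cs^{n+1}(1+\ell)^{-n-1}$ and $e^{-\tau/s^A}\le s^{A/2}(1+\tau)^{-1/2}$. Since $A/2=n+2$, this gives
\[
|\Xi_\tau|=\int_1^\infty e^{-\ell/s-\tau/s^A}s^{-A-\gamma}\,\d s\le C(1+|x|)^{-n-1}(1+\tau)^{-\frac12}.
\]
Now $1+\tau\ge c\mu(1+|t|)$, $|\tau'|\le\mu$ and $\tau''=\mu\cosh^{-2}t$, so that
\begin{equation}\label{eq:Xitau}
|\Xi_\tau\tau'|\le C\mu^{\frac12}\jy^{-\frac12},\qquad|\Xi_\tau\tau''|\le C\mu\jy^{-n}.
\end{equation}
Together with $|D\ell|\le C$ and $|\ell_t|\le|\eps_t|$, this proves the bounds on $D\Phi$ and $\Phi_t$. Next,
\[
\delta|\Xi|+w\ell\le2\delta\int_1^\infty\min\{1,(\ell+\tau)/s\}\,s^{-\gamma}\,\d s\le C\delta\jy^{1-\gamma},
\]
and $|\ell-x\cdot D_x\ell|=\frac\eps\ell|\eps-x\cdot D_x\eps|\le C\mu$. The bound on $\Phi$ follows, and so does the second half of \eqref{eq:first}, because $\Phi-x\cdot D_x\Phi=(m-w)(\ell-x\cdot D_x\ell)+w\ell+\delta\Xi$.

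For \eqref{eq:second}, write $\ell_v=D\ell\cdot v$ and $\eps_v=D\eps\cdot v$. Then
\[
D^2\Phi(v,v)=(m-w)D^2\ell(v,v)+\delta\,\Xi_\tau\tau''v_t^2+\delta\int_1^\infty\Big(\frac{\ell_v}s+\frac{\tau'v_t}{s^A}\Big)^2e^{-\ell/s-\tau/s^A}s^{-\gamma}\,\d s.
\]
On $\jy\le s\le2\jy$ the exponential is at least $e^{-2}$. Hence the integral is at least $c\jy^{-1-\gamma}\ell_v^2-C\mu^2\jy^{1-2A}|v|^2$. Moreover,
\[
\ell\,D^2\ell(v,v)=|v_x|^2+\eps_v^2-\ell_v^2+\eps D^2\eps(v,v),\qquad\ell_v^2\le|v_x|^2+\eps_v^2,
\]
whence $D^2\ell(v,v)\ge\jy^{-1}(|v_x|^2-\ell_v^2)_+-C\mu\jy^{-n}|v|^2$. We conclude by \eqref{eq:Xitau} and the inequality $\ell_v^2+(|v_x|^2-\ell_v^2)_+\ge|v_x|^2$.
\end{proof}

\subsection{The conformal factor}
On $\R^{n+1}$ define
\begin{gather*}
Q\coloneqq1+\frac{t^2}{n-1}+|x|^2+z^2,\qquad F(Q)\coloneqq Q^{-\frac{n-2}2}-\tfrac12Q^{-\frac{n-2+\gamma}2},\\
\sigma\coloneqq\eta\Big(F(Q)-\beta z\,Q^{-\frac{n-1+\gamma}2}\Big)\ge0.
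\end{gather*}
Let $\Sigma\subset\R^{n+1}$ be the graph of $\Phi$, identified with $\R^n$, and put $o=0$. The metric we are after is
\[
g\coloneqq e^{2\sigma}g_\Phi,\qquad g_\Phi\coloneqq|\d y|^2+\d\Phi^2.
\]
On $\Sigma$ we have $c\jy^2\le Q\le C\jy^2$, and therefore the ambient derivatives of $\sigma$ satisfy
\begin{equation}\label{eq:sigma}
|D^i\sigma|\le C\eta\jy^{2-n-i},\qquad i=0,1,2.
\end{equation}
In particular $|\d y|^2\le g\le C|\d y|^2$, and $g$ is complete.

\begin{proposition}\label{prop:curv}
The parameters can be chosen, with $\eta$ as small as we wish, so that
\[
\Ric_g>0,\qquad\Sect_g\ge-C\eta(1+\sfd_o)^{-n}.
\]
\end{proposition}
\begin{proof}
\noindent\textsc{Step 1: choice of $\beta$}. For an $(n-1)$-dimensional subspace $\Pi\subset\{t=0\}$ of $\R^{n+1}$, let
\[
L_\Pi\phi\coloneqq(n-1)\phi_{tt}+\tr_\Pi D^2\phi.
\]
We have $L_\Pi Q=2n$ and $(n-1)Q_t^2+|D^\Pi Q|^2\le4Q$, where $D^\Pi$ is the component of the gradient in $\Pi$. Also $F''\ge0$ on $[1,\infty)$, because $(n-2+\gamma)(n+\gamma)\le2n(n-2)$. Hence
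\[
L_\Pi(F(Q))\le2nF'(Q)+4QF''(Q)=-\tfrac12\gamma(n-2+\gamma)\,Q^{-\frac{n+\gamma}2}.
\]
The Hessian of $zQ^{-(n-1+\gamma)/2}$ is bounded by $CQ^{-(n+\gamma)/2}$. We can thus fix $\beta=\beta(n)$ so that, on $\Sigma$ and for every $\Pi$,
\begin{equation}\label{eq:L}
L_\Pi\sigma\le-c\eta\jy^{-n-\gamma}.
\end{equation}

\noindent\textsc{Step 2: convexity}. Let $W=\sqrt{1+|D\Phi|^2}$ and let $\nu=(-D\Phi,1)/W$ be the upward normal. By \eqref{eq:first} and $\mu\le\delta^2$,
\[
|\partial_\nu Q|=\frac2W\Big|\Phi-x\cdot D_x\Phi-\frac{t\Phi_t}{n-1}\Big|\le C\delta\jy^{1-\gamma}.
\]
Since $\partial_\nu z=1/W$, we get $-\partial_\nu\sigma\ge\eta(c\beta-C\delta)\jy^{1-n-\gamma}$. Fix $\delta$ so that $c\beta-C\delta\ge c\beta/2$. Up to the factor $e^\sigma$, the second fundamental form of $\Sigma$ in $(\R^{n+1},e^{2\sigma}g_{\rm eucl})$ is
\[
\mathcal B\coloneqq W^{-1}D^2\Phi-(\partial_\nu\sigma)g_\Phi.
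\]
If $\mu$ is small compared with $\eta$, the last term absorbs the negative term of \eqref{eq:second}, and so
\begin{equation}\label{eq:B}
\mathcal B(\xi,\xi)\ge c\delta\jy^{-1-\gamma}|\xi_x|^2,\qquad\forall\,\xi=(\xi_t,\xi_x,\xi_z)\in T\Sigma.
\end{equation}

\noindent\textsc{Step 3: curvature}. For $g_\Phi$-orthonormal $\xi,\zeta\in T\Sigma$, the Gauss equation reads
\begin{equation}\label{eq:Gauss}
e^{2\sigma}\Sect_g(\xi\wedge\zeta)=\det\mathcal B|_{\xi\wedge\zeta}-D^2\sigma(\xi,\xi)-D^2\sigma(\zeta,\zeta)+(\partial_\xi\sigma)^2+(\partial_\zeta\sigma)^2-|D\sigma|^2.
\end{equation}
The determinant is nonnegative by \eqref{eq:B}. The bound on $\Sect_g$ then follows from \eqref{eq:sigma} and $1+\sfd_o\le C\jy$.

Now fix a $g_\Phi$-unit vector $\xi$, and let $\Pi\coloneqq\{(0,v,D_x\Phi\cdot v)\colon v\in\R^{n-1}\}\subset T\Sigma$. Since $n-1\ge2$, there is a unit vector $v\perp\xi_x$. If $\xi_x\ne0$, then on the plane spanned by $\xi$ and $(0,v,D_x\Phi\cdot v)$ the determinant of $\mathcal B$ is at least $c\delta^2\jy^{-2-2\gamma}|\xi_x|^2$, by \eqref{eq:B}. Summing \eqref{eq:Gauss} over an orthonormal basis of $\xi^\perp$ adapted to this plane, we obtain in all cases
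\[
\Ric_g(\xi,\xi)\ge c\delta^2\jy^{-2-2\gamma}|\xi_x|^2-(n-2)D^2\sigma(\xi,\xi)-\tr_{T\Sigma}D^2\sigma-C\eta^2\jy^{2-2n}.
\]
Up to sign, $\xi$ differs from $\partial_t$ by at most $C(|\xi_x|+|\Phi_t|)$, and the unit normal to $\Pi$ inside $T\Sigma$ differs from $\partial_t$ by at most $C|\Phi_t|$. Therefore
\[
(n-2)D^2\sigma(\xi,\xi)+\tr_{T\Sigma}D^2\sigma\le L_\Pi\sigma+C\eta\jy^{-n}\big(|\xi_x|+\mu^{\frac12}\jy^{-\frac12}\big).
\]
By Young's inequality, the term linear in $|\xi_x|$ is absorbed by the quadratic one, at the cost of $C\eta^2\delta^{-2}\jy^{2+2\gamma-2n}$. Since $n\ge2+3\gamma$, we have $2+2\gamma-2n\le-n-\gamma$. Recalling \eqref{eq:L}, we arrive at
\[
\Ric_g(\xi,\xi)\ge\eta\big(c-C\eta\delta^{-2}-C\mu^{\frac12}\big)\jy^{-n-\gamma}.
\]
This is positive if $\eta$, and then $\mu$, are small enough.
\end{proof}

\subsection{Limits at infinity}
From now on the parameters are fixed. As $|y|\to\infty$, the functions $\sigma$, $\Phi_t$ and $w$ tend to zero, the last one by dominated convergence. Since $|D\ell-D|x||\le\eps/|x|+|D\eps|$, formula \eqref{eq:DPhi} gives
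\begin{equation}\label{eq:asym}
|g-g_{\sf C}|\le o(1)+C\eps/|x|\qquad\text{as }|y|\to\infty.
\end{equation}

\begin{lemma}\label{lem:limits}
Let $T_j(y)=(t_j,0)+r_jy$ and $g_j\coloneqq r_j^{-2}T_j^*g$. Suppose either that $r_j\to\infty$, or that we are in case {\rm(a)} with $r_j=1$ and $t_j\to\infty$. Then $g_j\to g_{\sf C}$ locally uniformly off the axis, and the induced distances converge locally uniformly on $\R^n$. In particular $g_{\sf C}$ is the asymptotic cone of $g$, we have $\avr(\R^n,g)=\theta$, and in case {\rm(a)}
\begin{equation}\label{eq:Vlimit}
\lim_{t\to\infty}V((t,0),r)=\theta,\qquad\forall r>0.
\end{equation}
\end{lemma}
\begin{proof}
The first claim is \eqref{eq:asym}. The distances $\sfd_j$ are equi-Lipschitz. Points off the axis are joined by almost minimizing curves for $g_{\sf C}$ that avoid the axis, so $\limsup\sfd_j\le\sfd_{\sf C}$. Conversely, cut a minimizing $g_j$-geodesic at its first and last points $y',y''$ in the tube $\{|x|\le s\}$, if there are any. On the two outer arcs $g_j\to g_{\sf C}$ uniformly. As $g_j\ge|\d y|^2$, the middle arc has length at least $|t'-t''|\ge\sfd_{\sf C}(y',y'')-Cs$. Letting $j\to\infty$ and then $s\to0$ gives $\liminf\sfd_j\ge\sfd_{\sf C}$. Volumes of balls converge by dominated convergence.
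\end{proof}

\section{A splitting principle}
In this section we prove Theorem \ref{thm:split}. We assume \eqref{eq:AVR} and write $B_R=B_R(o)$. For $q\in M$ let $b_q\coloneqq\sfd(\cdot,q)-\sfd_o(q)$. A \emph{horofunction} is a locally uniform limit $b$ of functions $b_{q_j}$ with $\sfd_o(q_j)\to\infty$. It is $1$-Lipschitz, vanishes at $o$, and is superharmonic by Laplacian comparison. From every point there issues a ray along which $b$ decreases with unit speed, so $|\nabla b|=1$ almost everywhere.

\subsection{The Laplacian of a horofunction}
\begin{lemma}\label{lem:mass}
If $b$ is a horofunction and the measure $\mm=-\Delta b$ satisfies $\mm(B_R)=o(R)$ as $R\to\infty$, then $M$ splits isometrically a line.
\end{lemma}
\begin{proof}
As $n\ge3$, a dyadic decomposition gives $\int_{M\setminus B_R}\sfd_o^{1-n}\,\d\mm=o(R^{2-n})$. By \eqref{eq:kernel}, the function
\[
v(x)\coloneqq\int\big(G(x,y)-G(o,y)\mathbf 1_{M\setminus B_1}(y)\big)\,\d\mm(y)
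\]
is then well defined in $W^{1,1}_{loc}(M)$, solves $-\Delta v=\mm$, and satisfies
\[
\fint_{B_R}|\nabla v|\le CR^{1-n}\mm(B_{2R})+C\int_{M\setminus B_{2R}}\sfd_o^{1-n}\,\d\mm=o(R^{2-n}).
\]
The function $u\coloneqq b-v$ is harmonic and $\big||\nabla u|-1\big|\le|\nabla v|$ almost everywhere. By the Bochner formula $(|\nabla u|-1)_+$ is subharmonic, so it vanishes by \eqref{eq:mean}. Hence $\phi\coloneqq1-|\nabla u|^2$ is nonnegative and superharmonic, and $\fint_{B_R}\phi=o(R^{2-n})$.

If $\phi\not\equiv0$, then $\phi>0$. Since $\sfd_o^{2-n}$ is subharmonic away from $o$ and tends to zero at infinity, the maximum principle gives $\phi\ge c\,\sfd_o^{2-n}$ outside $B_1$, a contradiction. So $|\nabla u|\equiv1$. The Bochner formula now gives $\nabla^2u=0$, and $M$ splits.
\end{proof}

\subsection{Almost concavity along rays}
The Hessian of $b_q$ can be controlled only at points whose geodesic to $q$ stays far from $o$. We first show that few points are excluded in this way.

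\begin{lemma}\label{lem:shadow}
For every horofunction $b$ and every $\alpha>0$ there is $\kappa\in(0,1/6)$ such that, for all large $R$,
\[
\Vol\big(\{x\in B_R\colon b(x)\ge\sfd_o(x)-6\kappa R\}\big)\le\alpha R^n.
\]
\end{lemma}
\begin{proof}
Suppose that this fails along $\kappa_i\to0$ and $R_i\to\infty$. Choose $a_i$ with $\sfd_o(a_i)=R_i=-b(a_i)$. The points $x$ of the $i$-th set satisfy $\sfd(x,a_i)\ge b(x)-b(a_i)\ge\sfd_o(x)+R_i-6\kappa_iR_i$. Passing to the limit, we find an asymptotic cone, a point $a$ at distance one from its tip $o$, and a compact set $Z$ with $\HH^n(Z)\ge\alpha$ on which $\sfd(\cdot,a)=\sfd_o+1$. The rays from the tip through $a$ and through any point of $Z\setminus\{o\}$ form a line. The cone splits along this line, and the identity $\sfd(\cdot,a)=\sfd_o+1$ then forces $Z$ to lie in the line. This contradicts $\HH^n(Z)>0$.
\end{proof}

For $x\notin\Cut(q)\cup\{q\}$, let $\zeta_x\colon[0,L]\to M$ be the unit speed minimizing geodesic from $x$ to $q$. The second variation formula, applied to parallel fields multiplied by $(1-2s/L)_+$, gives
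\begin{equation}\label{eq:hess}
\nabla^2b_q(x)\le\Big(\frac2L+k_q(x)\Big)g,\qquad k_q(x)\coloneqq\int_0^{L/2}K(\zeta_x(s))\,\d s.
\end{equation}
Given $\kappa\in(0,1/6)$, set $\Omega_q\coloneqq\{b_q<(1-2\kappa)\sfd_o\}$.

\begin{lemma}\label{lem:k}
Assume \eqref{eq:H} and fix $\kappa$. Then $\int_{\Omega_q\cap(B_{2S}\setminus B_S)}k_q=o(S)$ as $S\to\infty$, uniformly in $q$.
\end{lemma}
\begin{proof}
By the triangle inequality, $\sfd_o(\zeta_x(s))$ is at least $\sfd_o(x)-s$ and at least $s-b_q(x)$. So for $x\in\Omega_q\setminus B_S$,
\[
\sfd_o(\zeta_x(s))\ge\kappa S+\big|s-(1-\kappa)\sfd_o(x)\big|.
\]
Consequently $h$ contributes $o(S^{1-n})$ to $k_q(x)$, and $o(S)$ to the integral. For the contribution of $f$, use polar coordinates $\d\Vol=J(r,v)\,\d r\,\d v$ centred at $q$. By Bishop--Gromov, $J(r,v)\le2^{n-1}J(r',v)$ for $r/2\le r'\le r$. Also, $B_{2S}$ meets only radii $r$ in an interval of length $4S$. By Fubini's theorem the contribution is at most $2^{n+1}S\int_{M\setminus B_{\kappa S}}f=o(S)$.
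\end{proof}

We shall average over the rays issuing from $o$. In polar coordinates centred at $o$, with $J=0$ beyond the cut locus, the ratio $J(r,v)/r^{n-1}$ decreases to a limit $J_\infty(v)$. This limit vanishes unless $v$ is the direction of a ray, and $\int J_\infty\,\d v=n\omega_n\theta$. Hence $\pi\coloneqq J_\infty\,\d v/(n\omega_n\theta)$ is a probability measure on the set of rays $\xi$ from $o$, and
\begin{equation}\label{eq:rays}
n\omega_n\theta\iint_0^\infty\phi(\xi(s))\,s^{n-1}\,\d s\,\d\pi(\xi)\le\int_M\phi,\qquad\text{for all Borel }\phi\ge0.
\end{equation}

\begin{proposition}\label{prop:most}
Assume \eqref{eq:H}, and suppose that some asymptotic cone contains a line. Then there are horofunctions $b^+,b^-$ whose sum $e$ has the following property. For every $\alpha\in(0,1)$ there are numbers $a_R=o(R^{2-n})$, $a_R>0$, such that for all large $R$ and all $S\ge R$
\[
\Vol\big(\{x\in B_S\colon e(x)<\min\nolimits_{\bar B_R}e-a_RS\}\big)\le\alpha\Vol(B_S).
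\]
\end{proposition}
\begin{proof}
The cone splits, so a line passes through its tip. Hence there are $L_j\to\infty$ and points $q_j^\pm$ with $\sfd_o(q_j^\pm)/L_j\to1$ and $\sfd(q_j^+,q_j^-)/L_j\to2$. We write $b_j^\pm,k_j^\pm,\Omega_j^\pm$ for the objects attached to $q_j^\pm$. Along a subsequence $b_j^\pm\to b^\pm$. By the triangle inequality,
\begin{equation}\label{eq:ej}
\inf_Me_j\ge-o(L_j),\qquad e_j\coloneqq b_j^++b_j^-.
\end{equation}
Let $\kappa$ be given by Lemma \ref{lem:shadow} for both $b^+$ and $b^-$, with $\alpha\omega_n\theta/8$ in place of $\alpha$. We take $R$ large, then $S\ge R$, and finally $j$ large depending on $R$ and $S$. Put $L_j'\coloneqq R^{1-n}L_j$.

\noindent\textsc{Step 1: good rays}. We claim that there are positive $E_R=o(R^{2-n})$, independent of $j$, such that a set of rays of $\pi$-measure at least $1-\alpha/2$ satisfies, for both signs,
\begin{equation}\label{eq:good}
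b_j^\pm(\xi(R))<(1-5\kappa)R,\qquad4R^{1-n}+\int_{\kappa R}^\infty\big(k_j^\pm\mathbf 1_{\Omega_j^\pm}\big)(\xi(s))\,\d s\le E_R,
\end{equation}
and $\xi(s)\notin\Cut(q_j^\pm)$ for almost every $s$. We call these rays good.

The function $s-b_j^\pm(\xi(s))$ is nondecreasing, and $|b_j^\pm-b^\pm|\le\kappa R$ on $B_R$. So if the first condition in \eqref{eq:good} fails, then $\xi([0,R))$ lies in the set of Lemma \ref{lem:shadow}. By \eqref{eq:rays}, this happens with probability at most $\alpha/4$. Next, \eqref{eq:rays} and Lemma \ref{lem:k}, summed over dyadic annuli, show that the $\pi$-average of the integral in \eqref{eq:good} is $o(R^{2-n})$, uniformly in $j$. By Markov's inequality we can choose $E_R$ so that the second condition fails with probability at most $\alpha/4$. The last condition holds for almost every ray, again by \eqref{eq:rays}. This proves the claim.

\noindent\textsc{Step 2: good rays stay in $\Omega_j^\pm$}. Let $\xi$ be good. On $[0,L_j']$ it stays at distance at least $L_j/2$ from $q_j^\pm$. The function $b_j^\pm\circ\xi$ is semiconcave there, so its distributional second derivative is bounded above by the absolutely continuous part, which is at most $4/L_j+k_j^\pm\circ\xi$ by \eqref{eq:hess}. In view of \eqref{eq:good}, we have the following fact:
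\begin{equation}\label{eq:slope}
\begin{gathered}
\text{on any subinterval of $(\kappa R,L_j')$ on which $\xi\in\Omega_j^\pm$,}\\
\text{the slope of $b_j^\pm\circ\xi$ increases by at most $E_R$.}
\end{gathered}
\end{equation}
Consider $\phi(s)\coloneqq(1-2\kappa)s-b_j^\pm(\xi(s))$, which is positive exactly when $\xi(s)\in\Omega_j^\pm$. We have $\phi(R)>3\kappa R$ and $\phi(\kappa R)\le2\kappa R$. Let $(s_1,s_2)$ be the component of $\{\phi>0\}\cap(\kappa R,L_j')$ containing $R$. Then $\phi(s_1)\le2\kappa R$, so the mean slope of $\phi$ on $(s_1,R)$ exceeds $\kappa$. For large $R$ we have $E_R<\kappa$, and \eqref{eq:slope} shows that $\phi$ is increasing on $(R,s_2)$. Hence $s_2=L_j'$.

\noindent\textsc{Step 3: conclusion}. By Step 2 and \eqref{eq:slope}, along a good ray the slope of $e_j\circ\xi$ increases by at most $2E_R$ on $(R,L_j')$. By \eqref{eq:ej}, its mean slope on $(S,L_j')$ is at least $-(o(L_j)+2S)/(L_j'-S)$, which tends to zero as $j\to\infty$. So the slope on $(R,S)$ is at least $-2E_R-o(1)$, uniformly over good rays. Since $e_j\to e$ uniformly on $\bar B_S$, for large $j$ we obtain
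\[
e(\xi(s))\ge\min\nolimits_{\bar B_R}e-3E_RS,\qquad0\le s\le S.
\]
By \eqref{eq:rays}, this inequality holds on a subset of $B_S$ of volume at least $(1-\alpha/2)\omega_n\theta S^n$. For large $R$ this is at least $(1-\alpha)\Vol(B_S)$. We take $a_R=3E_R$.
\end{proof}

\subsection{Proof of the splitting theorem}
\begin{proof}[Proof of Theorem \ref{thm:split}]
Apply Proposition \ref{prop:most} with $\alpha=1/(4C_n)$, where $C_n\ge1$ is as in \eqref{eq:mean}. Fix a large $R$, let $x_0$ be a minimum point of $e$ on $\bar B_R$, and set
\[
\mathcal D(S)\coloneqq e(x_0)-\min\nolimits_{\bar B_S}e\in[0,2S],\qquad S\ge R.
\]
The function $(e(x_0)-2a_RS-e)_+$ is subharmonic. On $B_{2S}$ it is at most $\mathcal D(2S)$, and it vanishes outside a fraction $\alpha$ of the volume. So \eqref{eq:mean} gives $\mathcal D(S)\le2a_RS+\frac14\mathcal D(2S)$. Iterating, and using $\mathcal D(S)\le2S$, we find $\mathcal D(S)\le4a_RS$ for all $S\ge R$. In other words,
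\[
e(x_0)-e\le4a_R\max\{R,\sfd_o\}\qquad\text{on }M.
\]
Let $\mm\coloneqq-\Delta e\ge0$. Since $e$ is Lipschitz, the heat flow representation and \eqref{eq:kernel} yield
\[
cR^{2-n}\mm(B_R)\le\int_0^{R^2}\!\!\int p_t(x_0,y)\,\d\mm(y)\,\d t=\int p_{R^2}(x_0,y)\big(e(x_0)-e(y)\big)\,\d\Vol(y)\le Ca_RR.
\]
Thus $\mm(B_R)=o(R)$. As $0\le-\Delta b^+\le\mm$, Lemma \ref{lem:mass} shows that $M=\R\times M'$ isometrically.

Finally, $K$ is continuous and invariant under translations along $\R$. If it did not vanish identically, we would have $K\ge c>0$ on $\R\times\mathcal U$ for some bounded open set $\mathcal U\neq\emptyset$, which is incompatible with \eqref{eq:H}. Hence $\Sect_g\ge0$.
\end{proof}

\section{Existence and nonexistence}
We now prove the remaining results. We begin with the two examples and end with the positive theorem.

\subsection{Nonnegative Ricci lower bound}
\begin{proof}[Proof of Theorem \ref{thm:main}]
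Let $g$ be the metric of Section \ref{sec:construction} in case (a), with $\eta$ small. Proposition \ref{prop:curv} and Lemma \ref{lem:limits} give \eqref{eq:curv}, and i) follows from \eqref{eq:Vlimit} and Bishop--Gromov.

Given $v>0$, let $r(t)$ be the radius of the ball of volume $v$ centred at $(t,0)$. By \eqref{eq:Vlimit}, $r(t)\to(v/\omega_n\theta)^{1/n}$ as $t\to\infty$. Then \eqref{eq:BG} gives $I(v)\le\lim nv/r(t)=c_\theta v^{(n-1)/n}$, and the opposite inequality is \eqref{eq:iso}. An isoperimetric set would attain equality in \eqref{eq:iso}. By Theorem \ref{thm:APPS}, $M$ would be a cone, hence isometric to $\R^n$ because it is smooth. This contradicts $\theta<1$ and proves ii).

For iii), use \eqref{eq:Vlimit} to choose $z_j$ on the axis with $\sfd_o(z_j)\ge j(1+\lambda_j)$ and $V(z_j,\lambda_j/j)\le\theta+1/j$. By monotonicity, $V(z_j,\lambda_js)\to\theta$ for every $s>0$. If $\phi$ is $U^{p^*}$ or $|U'|^p$, then $s^n\phi'(s)$ is integrable on $(0,\infty)$, and by dominated convergence
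\[
\lambda_j^{-n}\int_M\phi\big(\sfd(\cdot,z_j)/\lambda_j\big)=-\omega_n\int_0^\infty\phi'(s)V(z_j,\lambda_js)s^n\,\d s\;\longrightarrow\;\theta\int_{\R^n}\phi(|y|)\,\d y.
\]
Since $U(|\cdot|)$ is extremal in $\R^n$, the ratio $\|U_{\lambda_j,z_j}\|_{L^{p^*}}/\|\nabla U_{\lambda_j,z_j}\|_{L^p}$ tends to $\theta^{\frac1{p^*}-\frac1p}S_{n,p}=\theta^{-\frac1n}S_{n,p}$.
\end{proof}

\begin{remark}\label{rmk:fail}
Let $u_j$ be the bubbles in Theorem \ref{thm:main} iii), normalized in $L^{p^*}$. Then $u_j\ge c\lambda_j^{-n/p^*}$ on $B_{\lambda_j}(z_j)$, a ball of volume at least $\theta\omega_n\lambda_j^n$. If $\lambda_j$ is bounded, $u_j$ therefore stays at positive distance in $L^{p^*}$, and by \eqref{eq:sob} in gradient norm, from any sequence that tends uniformly to zero. Nor can $u_j$ be asymptotic to multiples of bubbles centred at $o$. These would exceed $\frac c2\lambda_j^{-n/p^*}$ somewhere in $B_{\lambda_j}(z_j)$, hence on all of $B_{\sfd_o(z_j)-\lambda_j}(o)$, and their $L^{p^*}$ norms would diverge.\fr
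\end{remark}

\subsection{Bounded geometry}
\begin{proof}[Proof of Theorem \ref{thm:bounded}]
Let $g$ be the metric of Section \ref{sec:construction} in case (b), with $\eta$ small, so that \eqref{eq:curv} holds as before. Constants may now depend on all the parameters. The derivatives of $\Phi$ of each positive order are bounded, and so are $\sigma$ and its derivatives. Thus the coefficients of $g$ are uniformly elliptic and bounded in every $C^i$ norm, which gives the bounds on curvature and injectivity radius.

Here $\ell$ does not depend on $t$, so $\bar g\coloneqq|\d y|^2+m^2\d\ell^2$ is a product metric. By \eqref{eq:DPhi}, \eqref{eq:first} and \eqref{eq:sigma},
\begin{equation}\label{eq:diff}
\bar g-g=(2m-w)w\,\d\ell^2+O(\jy^{-\frac12}).
\end{equation}
The right hand side tends to zero at infinity. Translating a bounded set $E$ of finite perimeter along the axis, and using the continuity of $I$, we get
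\begin{equation}\label{eq:competitor}
I(\Vol_{\bar g}(E))\le P_{\bar g}(E).
\end{equation}
Suppose by contradiction that there are isoperimetric sets $E_j$ of volumes $r_j^n\to\infty$. We pass to subsequences without further mention.

\noindent\textsc{Step 1: blow-down}. The profile is concave and nonnegative, so \eqref{eq:profile} gives $I(v)\le I(v')+Cv^{-1/n}|v-v'|$ for all $v,v'>0$. Hence $P(E_j)\le P(E)+Cr_j^{-1}\Vol(E\triangle E_j)$ for every set $E$ of finite volume. We compare $E_j$ with $E_j$ minus a Euclidean ball, and recall that $g$ is uniformly equivalent to the Euclidean metric. The usual argument (as in \cite[Theorem 21.11]{Ma}) shows that, after a modification on a null set, $\tilde E_j\coloneqq E_j/r_j$ satisfies the Euclidean density estimates
\begin{equation}\label{eq:density}
|\tilde E_j\cap B_s(y)|\ge cs^n\quad(y\in\tilde E_j),\qquad\HH^{n-1}(\partial^*\tilde E_j\cap B_s(y))\le Cs^{n-1}\quad(y\in\R^n),
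\end{equation}
for $s\le s_0$, with constants independent of $j$.

Thus $\tilde E_j$ consists of a fixed number of clusters of bounded diameter, with volumes bounded below and diverging mutual distances. Apply \eqref{eq:iso} to each cluster. Since $P(E_j)=(c_\theta+o(1))r_j^{n-1}$ by \eqref{eq:profile}, the strict concavity of $v^{(n-1)/n}$ shows that there is only one cluster. Its distance from the axis is bounded. Otherwise, by \eqref{eq:asym}, the rescaled metric on it would be uniformly close to one with constant coefficients, and the Euclidean isoperimetric inequality would give $c_1\le c_\theta$.

So there are $t_j$ such that, with $T_j$ and $g_j$ as in Lemma \ref{lem:limits}, the sets $Z_j\coloneqq T_j^{-1}(E_j)$ lie in a fixed compact set and converge in $L^1$ to a set $B$ of unit $g_{\sf C}$-volume. Covering the axis by balls and using \eqref{eq:density}, we get for small $s$
\begin{equation}\label{eq:tube}
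\int_{\partial^*Z_j\cap\{|x|<s\}}|x|^{-\gamma}\,\d\HH^{n-1}\le Cs^{n-2-\gamma}.
\end{equation}
In particular no perimeter concentrates on the axis, and $P_{g_{\sf C}}(Z_j)\to c_\theta$. By lower semicontinuity and Theorem \ref{thm:APPS}, $P_{g_{\sf C}}(B)=c_\theta$ and $B$ is a $g_{\sf C}$-ball centred on the axis. Changing $t_j$, we may assume that its centre is the origin; let $\rho$ be its radius. By Reshetnyak's continuity theorem \cite[Theorem 2.39]{AFP}, integrals over $\partial^*Z_j$ of continuous functions of the point and of the normal, supported away from the axis, converge to the corresponding integrals over $\partial B$.

\noindent\textsc{Step 2: the difference of the metrics}. Let $\varrho\coloneqq1+|x|+|t|^{1/A}$, which is comparable to $s_*\coloneqq1+\ell+\tau^{1/A}$. The function $e^{-\ell/s-\tau/s^A}$ lies in $[e^{-2},1]$ for $s\ge s_*$, and is at most $e^{2-s_*/s}$ for all $s\ge1$. From \eqref{eq:DPhi} we deduce
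\[
c\varrho^{-\gamma}\le w\le C\varrho^{-\gamma},\qquad|D_xw|\le C\varrho^{-\gamma-1},\qquad|w_t|\le C\varrho^{-\gamma-A}.
\]
Set $\varrho_j\coloneqq r_j+|t_j|^{1/A}$ and $\alpha_j\coloneqq\varrho_j^{-\gamma}\to0$. On a fixed compact set we have $c|x|\varrho_j\le\varrho\circ T_j\le C\varrho_j$. So the functions $w_j\coloneqq\alpha_j^{-1}w\circ T_j$ satisfy
\[
c\le w_j\le C|x|^{-\gamma},\qquad|D_xw_j|\le C|x|^{-\gamma-1},\qquad|\partial_tw_j|\le Cr_j^{1-A}|x|^{-\gamma-A}.
\]
They converge locally uniformly off the axis to a positive function $w_\infty$ that does not depend on $t$. The error term in \eqref{eq:diff} is at most $C\varrho^{-1/4}w$. Let $\bar g_j\coloneqq r_j^{-2}T_j^*\bar g$, let $r\coloneqq\sqrt{1+m^2}\,|x|$ be the $g_{\sf C}$-distance from the axis, and put $\psi\coloneqq mw_\infty/(1+m^2)$. We have shown that
\begin{equation}\label{eq:firstorder}
\alpha_j^{-1}|\bar g_j-g_j|\le C|x|^{-\gamma},\qquad\alpha_j^{-1}(\bar g_j-g_j)\to2\psi\,\d r^2\quad\text{locally uniformly off the axis}.
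\end{equation}

\noindent\textsc{Step 3: a better competitor}. Integrals and normals below refer to $g_{\sf C}$. Let $\Psi\coloneqq\int_B\psi>0$. On $\partial B$ the unit normal satisfies $\nu_t=t/\rho$ and $\nu_t^2+\nu_r^2=1$. Integrating along lines parallel to the axis, and using $P_{g_{\sf C}}(B)=n/\rho$, we find
\[
\int_{\partial B}\psi(1-\nu_r^2)=\frac1\rho\int_{\partial B}\psi\,t\,\nu_t=\frac\Psi\rho,\qquad\int_{\partial B}(1-\nu_t^2)=\frac{n-1}\rho.
\]
We expand the volume and area elements to first order in the metric. By \eqref{eq:firstorder}, \eqref{eq:tube} and Step 1,
\[
\Vol_{\bar g_j}(Z_j)=1+\alpha_j(\Psi+o(1)),\qquad P_{\bar g_j}(Z_j)=P_{g_j}(Z_j)+\alpha_j\Big(\frac\Psi\rho+o(1)\Big).
\]
Let $Z_j'$ be the image of $Z_j$ under $(t,x)\mapsto(\lambda t,x)$, where $\lambda\coloneqq1/\Vol_{\bar g_j}(Z_j)$. As $\bar g_j$ is a product, $Z'_j$ has unit $\bar g_j$-volume, and the area element is multiplied by $(\nu_t^2+\lambda^2(1-\nu_t^2))^{1/2}$, with $\nu$ now the $\bar g_j$-normal. Therefore
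\[
P_{\bar g_j}(Z_j')=P_{\bar g_j}(Z_j)-\alpha_j\Big(\frac{(n-1)\Psi}\rho+o(1)\Big)=P_{g_j}(Z_j)-\alpha_j\Big(\frac{(n-2)\Psi}\rho+o(1)\Big).
\]
Since $n\ge3$, this is less than $P_{g_j}(Z_j)$ for large $j$. Scaling back and applying \eqref{eq:competitor} to $T_j(Z_j')$, we obtain $I(r_j^n)<P(E_j)$, a contradiction.
\end{proof}

\subsection{Almost nonnegative sectional curvature}
\begin{proof}[Proof of Theorem \ref{thm:positive}]
By Theorem \ref{thm:split}, either $\Sect_g\ge0$ or no asymptotic cone of $M$ contains a line. In both cases Theorem \ref{thm:ABFP} gives isoperimetric sets of all large volumes. In the first case the statement on extremizing sequences is \cite[Theorem 1.2]{NV}.

In the second case $k=0$, and we may take $o=y_0$. By a diagonal argument, it suffices to prove \eqref{eq:close} along a subsequence of any given extremizing sequence. By \cite[Theorem 5.1 and the proof of Theorem 5.2]{NV}, there are a subsequence and $a_j,\lambda_j,z_j$ with the following properties. The spaces $(M,\lambda_j^{-1}\sfd,z_j)$ converge to a cone of asymptotic volume ratio $\theta$, the points $z_j$ converge to a tip, and \eqref{eq:close} holds. Moreover, \eqref{eq:close} remains true if $z_j$ is moved by a distance $o(\lambda_j)$. So it is enough to show that $R_j\coloneqq1+\sfd_o(z_j)$ is $o(\lambda_j)$.

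If not, then $\lambda_j\le CR_j$ along a subsequence. Since $V(z_j,s\lambda_j)\to\theta$ for every $s>0$, monotonicity gives $V(z_j,sR_j)\to\theta$ for every $s>0$. If $z_j$ accumulates at a point $z\in M$, then $V(z,\cdot)\equiv\theta$, which forces $\theta=1$. Otherwise $R_j\to\infty$, and in an asymptotic cone along $R_j$ the points $z_j$ converge to a second tip, at distance one from the first. That cone contains a line. Both alternatives are excluded, and the proof is complete.
\end{proof}

\end{document}
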